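# Almost every integer is the trace of a low-lying closed geodesic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bourgain–Kontorovich local–global conjecture for traces of continued fraction semigroups of dimension close to 1, outside an exceptional set of size $O(N^{1-c})$, with an asymptotic formula. We also prove that every finitely generated subgroup of $\mathrm{SL}_2(\mathbb Z)$ with critical exponent at least $12/13$ has a trace set of positive density. Positive density was previously unknown both for these semigroups and for groups without parabolic elements. Finally, we show that the conjecture as originally stated is false.

## 1. Introduction

Put $M_a=\begin{pmatrix}0&1\\1&a\end{pmatrix}$, and $M_u=M_{a_1}\cdots M_{a_k}$ for a word $u=a_1\cdots a_k$. For a finite alphabet $\mathcal A\subset\mathbb N$, let $\Gamma_{\mathcal A}$ be the semigroup of the $M_u$ with $u$ a word of even length over $\mathcal A$. Let $\delta_{\mathcal A}$ be the Hausdorff dimension of the set of continued fractions with all digits in $\mathcal A$. Put
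$$\mathcal M_{\mathcal A}(t)=\#\{\gamma\in\Gamma_{\mathcal A}:\operatorname{tr}\gamma=t\}.$$
An integer is *admissible* if it is a trace of $\Gamma_{\mathcal A}$ modulo every $q$.

**Conjecture** (Bourgain–Kontorovich [BK3]). If $\delta_{\mathcal A}>1/2$, then every large admissible $t$ is a trace of $\Gamma_{\mathcal A}$, and $\mathcal M_{\mathcal A}(t)>t^{2\delta_{\mathcal A}-1-o(1)}$.

### Previous results

The sector estimates of Bourgain, Kontorovich and Sarnak [BKS] were developed to find which integers a linear form takes on a thin group. For forms $\langle v\gamma,w\rangle$ this led to density-one theorems [BK1, BK2]. Recent preprints of Shkredov [Sh] and Zhang [Z] announce Zaremba's conjecture with a large absolute bound. These results all concern linear forms of rank one.

The trace has rank two, and much less is known about it.

* For $\delta_{\mathcal A}$ near 1, the traces of $\Gamma_{\mathcal A}$ have exponent of distribution $1/3-\varepsilon$, and infinitely many have at most four prime factors [BK3].
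* An argument of Bourgain [K] gives $N^{\alpha}$ traces up to $N$, with $\alpha=\alpha(\mathcal A)<1$.
* Kontorovich and Zhang [KZ] prove a density-one theorem for Zariski dense groups that contain a parabolic element. They point out that even a positive proportion of traces is unknown for the semigroups $\Gamma_{\mathcal A}$ and for groups without parabolics.

### New results

For $t\ge3$, let $\mathcal C_t$ be the set of conjugacy classes of trace $t$ in $\mathrm{SL}_2(\mathbb Z)$. These are the oriented closed geodesics of length $\ell_t=2\log\frac{t+\sqrt{t^2-4}}2$ on the modular surface. Let $m(\gamma)$ be the length of the primitive geodesic underlying $\gamma$.

Each class contains $M_u$ for a word $u$ of even length, unique up to even cyclic shifts. Put $w_{\mathcal A}(\gamma)=1$ if all letters of $u$ lie in $\mathcal A$, and $w_{\mathcal A}(\gamma)=0$ otherwise. Set
$$H(t)=\sum_{\gamma\in\mathcal C_t}m(\gamma),\qquad H_{\mathcal A}(t)=\sum_{\gamma\in\mathcal C_t}m(\gamma)w_{\mathcal A}(\gamma).$$

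**Theorem 1.** There are absolute constants $\delta_0<1$ and $c>0$ such that the following holds for every finite $\mathcal A$ with $\delta=\delta_{\mathcal A}>\delta_0$. For all but $O(N^{1-c})$ integers $3\le t\le N$,
$$H_{\mathcal A}(t)=H(t)\,t^{2\delta-2}\bigl(1+O(t^{-c})\bigr).$$
For these $t$ we have $\mathcal M_{\mathcal A}(t)=t^{2\delta-1+o(1)}$.

Thus one compact subset of the modular surface contains closed geodesics of almost every possible length. Also, almost every prime is a trace of $\Gamma_{\mathcal A}$.

**Theorem 2.** Let $\Gamma<\mathrm{SL}_2(\mathbb Z)$ be finitely generated, with critical exponent $\delta\ge12/13$. Then $\{|\operatorname{tr}\gamma|:\gamma\in\Gamma\}$ has positive lower density in $\mathbb N$.

**Theorem 3.** Let $\mathcal A=\{76,176,\dots,76+100k\}$ with $k$ large. Then $\delta_{\mathcal A}>1/2$. For every prime $p\equiv\pm1\pmod5$, the integer $80p^2+2$ is admissible but is not a trace of $\Gamma_{\mathcal A}$.

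So in general the conjecture must allow an infinite exceptional set. We do not reach the threshold $1/2$ in Theorems 1 and 2, and we have not computed $\delta_0$.

### Method

We do not use the circle method. As in Linnik's ergodic method (see [ELMV]), we use the fact that Hecke correspondences preserve the trace. Averaging the indicator function of the thin set over many Hecke operators therefore essentially preserves its mass on each $\mathcal C_t$.

The second moment of this average counts closed geodesics on $\Gamma_0(pq)\backslash\mathbb H$ whose two projections to the modular surface both lie in the thin set. We show that these two conditions are essentially independent.

## 2. Hecke operators on conjugacy classes

Throughout, $n$ is $1$, a prime, or a product of two distinct primes. Let $\mathcal S_n$ be the set of sublattices of index $n$ in $\mathbb Z^2$, so that $n\le|\mathcal S_n|\le2n$.

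Let $\mathcal X$ be the space of planar lattices of covolume one, with Haar probability measure $P_\infty$. After rescaling, $\mathcal S_n\subset\mathcal X$. Let $P_n$ be the uniform probability measure on $\mathcal S_n$.

We use the following known facts.

**(F1)** $H(t)=t^{1+o(1)}$, by the class number formula and Siegel's theorem. Also $\sum_{t\le N}H(t)^2\ll N^3$ [Pe].

**(F2)** The nonzero Laplace spectrum of $\Gamma_0(n)\backslash\mathbb H$ lies in $[975/4096,\infty)$ [KS]. Consequently the actions of $\mathrm{SL}_2(\mathbb Z)$ on the sets $\mathcal S_n$ form an expander family [Lu].

**(F3)** Let $\mathbf T_n$ be the operator on $L^2(\mathcal X)$ that averages over rescaled sublattices of index $n$. On functions of mean zero its norm is $O(n^{-1/5})$ [COU, KS].

**(F4)** The $P_\infty$-probability that a lattice has a nonzero vector in a Borel set $B$ is at most $\operatorname{area}(B)$. This follows from Siegel's mean value theorem.

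For real functions on $\mathcal C_t$ put $\langle f,g\rangle_t=\sum_\gamma m(\gamma)f(\gamma)g(\gamma)$. If $\sigma\in\mathcal S_n$ and $\gamma\sigma=\sigma$, let $\gamma_\sigma\in\mathcal C_t$ be the class of $\gamma$ written in a positively oriented basis of $\sigma$. Define
$$T_nf(\gamma)=\sum_{\sigma\in\mathcal S_n,\ \gamma\sigma=\sigma}f(\gamma_\sigma).$$

**Lemma 2.1.** The operator $T_n$ is self-adjoint, and $T_pT_q=T_{pq}$ for primes $p\ne q$. We have $T_p1\le p+1$. If $p$ is odd and $t\not\equiv\pm2\pmod{p^2}$, then $T_p1=1+\bigl(\frac{t^2-4}{p}\bigr)$ on $\mathcal C_t$.

*Proof.* Fix $\gamma_0$ of trace $t$. Then $\mathcal C_t$ is the set of $\gamma_0$-stable lattices $\Lambda\subset\mathbb Q^2$, modulo the centralizer of $\gamma_0$ in $\mathrm{GL}_2^+(\mathbb Q)$. If $U_\Lambda$ is the stabilizer of $\Lambda$ in that centralizer, then $m(\Lambda)=\ell_t/[U_\Lambda:\pm\langle\gamma_0\rangle]$. Hence
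$$\langle f,T_ng\rangle_t=\sum_{(\Lambda,\Lambda')}\frac{\ell_t\,f(\Lambda)g(\Lambda')}{[U_\Lambda\cap U_{\Lambda'}:\pm\langle\gamma_0\rangle]},$$
summed over orbits of stable pairs with $[\Lambda:\Lambda']=n$. The map $(\Lambda,\Lambda')\mapsto(\Lambda',n\Lambda)$ is an involution on these orbits, which gives self-adjointness.

Multiplicativity follows from the Chinese remainder theorem. Finally, $T_p1(\gamma)$ counts the eigenlines of $\gamma$ modulo $p$, and $\gamma\equiv\pm I\pmod p$ forces $t\equiv\pm2\pmod{p^2}$. ∎

Let $3\le P\le N^{1/3}$, and let $\mathcal P$ be the set of primes in $(P,2P]$. Call $t$ *good* if $t\not\equiv\pm2\pmod{p^2}$ for all $p\in\mathcal P$. All but $O(N/P)$ integers $t\le N$ are good. For a class function $w$ put
$$S=\frac1{|\mathcal P|}\sum_{p\in\mathcal P}T_pw,\qquad b(t)=1+\frac1{|\mathcal P|}\sum_{p\in\mathcal P}\Bigl(\frac{t^2-4}p\Bigr).$$
Then
$$\langle S,1\rangle_t=b(t)\langle w,1\rangle_t\quad\text{for good }t,\qquad\quad\sum_{t\le N}|b(t)-1|^2\ll \frac N{|\mathcal P|}.\tag{2.1}$$
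The identity follows from Lemma 2.1. For the estimate, note that $\sum_{t\bmod p}\bigl(\frac{t^2-4}p\bigr)=-1$. So each off-diagonal character sum is $O(N/P^2+P^2)=O(N/P)$.

## 3. Proof of Theorem 2

In this section constants may depend on $\Gamma$. We work in $G=\mathrm{PSL}_2(\mathbb R)$ and put $\Gamma_1=\mathrm{PSL}_2(\mathbb Z)$. Passing to a subgroup of finite index, we may assume $\Gamma$ is torsion-free.

If $\Gamma$ contains a parabolic $u$, then for suitable $\gamma$ the traces of $\gamma u^k$ fill an arithmetic progression. So assume it contains none. Then $Y=\Gamma\backslash\mathbb H$ consists of a compact convex core and finitely many funnels. The bottom of its spectrum is $\delta(1-\delta)$ [Pa]. Put $\kappa=1-\delta\le1/13$.

Let $w(\gamma)$ be the number of fixed points of $\gamma$ on $\Gamma\backslash\Gamma_1$. Then $\langle w,1\rangle_t$ is the sum of the primitive lengths of the oriented closed geodesics of length $\ell_t$ on $Y$. The prime geodesic theorem [La] gives
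$$\sum_{t\le N}\langle w,1\rangle_t\asymp N^{2-2\kappa}.\tag{3.1}$$

Take $P=N^{2\kappa+10^{-4}}$, with $N$ large.

**Proposition 3.1.** If $n=pq$ with distinct $p,q\in\mathcal P$, then $\sum_{t\le N}\langle w,T_nw\rangle_t\ll N^{2-4\kappa}$.

*Proof.* Let $\mathrm{Mat}_n$ be the set of integer $2\times2$ matrices of determinant $n$, modulo sign. Put
$$Y_n=(\Gamma\times\Gamma)\backslash(\mathrm{Mat}_n\times\mathbb H),\qquad(\gamma_1,\gamma_2)(h,z)=(\gamma_2h\gamma_1^{-1},\gamma_1z).$$
This disconnected surface covers $Y$ in two ways, by $\pi_1(h,z)=\Gamma z$ and $\pi_2(h,z)=\Gamma hz$.

The same construction for $\Gamma_1$ gives $X_n=\Gamma_0(n)\backslash\mathbb H$, of area $V\asymp n$, and $Y_n$ covers $X_n$. A unit tangent vector of $X_n$ has two images in $\Gamma_1\backslash G$. Its fibre in $T^1Y_n$ is the product of the fibres of $\Gamma\backslash G$ over these two images. Thus $\langle w,T_nw\rangle_t$ is the sum of the primitive lengths of the oriented closed geodesics of length $\ell_t$ on $Y_n$.

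Choose $\vartheta:Y\to[0,\pi/2]$ with $|\nabla\vartheta|\le1/100$, vanishing within distance 1 of the core and equal to $\pi/2$ outside a compact set $K_0$. Each fibre of $\Gamma\backslash G\to\Gamma_1\backslash G$ contains at most $D=D(\Gamma)$ vectors based in $K_0$. In particular $w\le D$. The set $Z=\pi_1^{-1}K_0\cap\pi_2^{-1}K_0$ is compact and has area at most $D^2V$.

*Step 1: a Nash inequality.* With $\lambda=0.237$, every $f\in H^1(Y_n)$ satisfies
$$\|\nabla f\|_2^2\ge\lambda\|f\|_2^2-V^{-1}\Bigl(\int_Z|f|\Bigr)^2.\tag{3.2}$$

To prove this, put $\vartheta_i=\vartheta\circ\pi_i$ and
$$f_0=f\cos\vartheta_1\cos\vartheta_2,\qquad f_1=f\sin\vartheta_1,\qquad f_2=f\cos\vartheta_1\sin\vartheta_2.$$
Then $\sum|f_i|^2=|f|^2$ and $\sum\|\nabla f_i\|_2^2\le\|\nabla f\|_2^2+2\cdot10^{-4}\|f\|_2^2$.

For $i=1,2$, the function $f_i$ is supported in covers of funnels, where the metric is $d\rho^2+\cosh^2\!\rho\,dy^2$. Substituting $g=f_i\sqrt{\cosh\rho}$ gives $\|\nabla f_i\|_2^2\ge\frac14\|f_i\|_2^2$.

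Let $u$ be the function on $X_n$ given by the $\ell^2$ norm of $f_0$ on each fibre. Then $\|u\|_2=\|f_0\|_2$, $\|\nabla u\|_2\le\|\nabla f_0\|_2$ and $\int u\le\int_Z|f|$. Apply (F2) to $u$ and add the three inequalities. Since $975/4096>0.238$, this proves (3.2).

*Step 2: the bottom of the spectrum.* We claim that the spectrum of $Y_n$ lies in $[\lambda_*,\infty)$, where
$$\lambda_*=s_*(1-s_*),\qquad s_*=1-2\kappa+C/\log n.$$

Suppose the bottom of the spectrum is $s_0(1-s_0)$ with $s_0>1-2\kappa$. It is then less than $0.14$. By (3.2) and Rellich's theorem, the essential spectrum lies in $[\lambda,\infty)$. So there is a nonnegative unit eigenfunction $\varphi$ at the bottom, and (3.2) gives $\langle\varphi,1_Z\rangle^2\gg V$.

Let $A_r$ be the operator that averages over circles of radius $r$. On the spectral value $s(1-s)$ with $s\in[\frac12,1]$, it acts by a positive scalar $\gg e^{-(1-s)r}$. On the spectrum above $1/4$ its norm is $O((1+r)e^{-r/2})$. Hence
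$$V^{-1}\langle A_r1_Z,1_Z\rangle\ge ce^{-(1-s_0)r}-C(1+r)e^{-r/2}.$$

For $x\in\Gamma_1\backslash G$, let $F(x)\le D$ count the vectors of $\Gamma\backslash G$ above $x$ whose geodesic is in $K_0$ at times $0$ and $r$. The spectral bound on $Y$ gives $\int F\ll e^{-\kappa r}$. By the description of the fibres of $T^1Y_n$ and (F3),
$$V^{-1}\langle A_r1_Z,1_Z\rangle=\langle F,\mathbf T_nF\rangle\ll e^{-2\kappa r}+n^{-1/5}.$$
Taking $r=\frac15\log n$ gives $e^{-(1-s_0)r}\ll e^{-2\kappa r}$, which is the claim.

*Step 3: the heat trace.* Let $p_\tau$ be the heat kernel of $Y_n$, and put $\Theta(\tau)=\int_Z\|p_\tau(z,\cdot)\|_2^2\,dz$. The injectivity radius of $Y_n$ is bounded below by that of $Y$, so $\Theta(1)\ll n$. Following Nash, apply (3.2) to $p_\tau(z,\cdot)$. With Step 2 this gives
$$\Theta'(\tau)\le-2\lambda\Theta(\tau)+2V^{-1}\|e^{-\tau\Delta}1_Z\|_2^2\le-2\lambda\Theta(\tau)+Ce^{-2\lambda_*\tau}.$$
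Therefore $\Theta(\tau)\ll e^{-2\lambda_*\tau}+ne^{-2\lambda\tau}$ for $\tau\ge1$.

Put $L=2\log N$ and $2\tau=L/(2s_*-1)$. We have $n\asymp e^{(2\kappa+10^{-4})L}$ and
$$(2\kappa+10^{-4})(1-4\kappa)+2\kappa(1-2\kappa)\le\tfrac{40}{169}+10^{-4}<\lambda.$$
So $n\ll e^{2(\lambda-\lambda_*)\tau}$, and for this $\tau$ we get $\Theta(\tau)\ll e^{-2\lambda_*\tau}$.

*Step 4: counting geodesics.* Let $B_R$ be the operator on $L^2(Y_n)$ induced by the kernel $1_{d(z,z')\le R}$ on $\mathbb H$. The kernel of $B_1B_{L+4}B_1$ on $\mathbb H$ is nonnegative, and it is $\gg1$ when $d(z,z')\le L+2$. Let $k$ be the corresponding kernel on $Y_n$. The 1-neighbourhood of every closed geodesic lies in $Z$. Unfolding as in the trace formula therefore gives
$$\sum_{t\le N}\langle w,T_nw\rangle_t\ll\int_Zk(z,z)\,dz.$$

On the spectral value $\nu=s(1-s)$ with $s\ge3/5$, the operator $B_{L+4}$ acts by $O(e^{sL})$. On the rest of the spectrum it is $O(e^{3L/5})$. Since $\nu-\lambda_*\le(s_*-s)(2s_*-1)$, we have $e^{sL}\le e^{s_*L}e^{-2\tau(\nu-\lambda_*)}$.

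The operator $B_1$ is bounded and commutes with $\Delta$, and its kernel has bounded $L^2$ norm in each variable. Hence
$$\int_Zk(z,z)\,dz\ll ne^{3L/5}+e^{s_*L+2\lambda_*\tau}\,\Theta(\tau)\ll e^{(1-2\kappa)L}.$$
Here we used $4\kappa+10^{-4}<2/5$ and $\log n\asymp L$. ∎

Now let $\mathcal G$ be the set of good $t\le N$ with $b(t)\ge1/2$ and $\langle w,1\rangle_t>0$. By (2.1), only $O(N/|\mathcal P|)$ integers fail one of the first two conditions. By (F1) they contribute $o(N^{2-2\kappa})$ to (3.1). Hence
$$\sum_{t\in\mathcal G}\langle S,1\rangle_t\gg N^{2-2\kappa}.$$

For good $t$ we have $T_pw\le2D$, so $\langle T_pw,T_pw\rangle_t\le4D\langle w,1\rangle_t$. For $p\neq q$ we have $\langle T_pw,T_qw\rangle_t=\langle w,T_{pq}w\rangle_t$. So Proposition 3.1 gives
$$\sum_{t\in\mathcal G}\langle S,S\rangle_t\ll N^{2-2\kappa}/|\mathcal P|+N^{2-4\kappa}\ll N^{2-4\kappa}.$$
By Cauchy–Schwarz, $\sum_{t\in\mathcal G}H(t)\gg N^2$. A second application, with (F1), gives $|\mathcal G|\gg N$. This proves Theorem 2. ∎

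## 4. Continued fractions of sublattices

Theorem 1 requires an asymptotic formula in place of Proposition 3.1. In Sections 4–8, $\mathcal A$ and $\mathcal B$ are subsets of $\mathbb N$, possibly infinite, that contain $\{1,\dots,A\}$. The letters $c,C>0$ and $\theta\in(0,1)$ denote constants that may change from line to line. Unless stated otherwise, **all constants are independent of $n$, $A$, $\mathcal A$ and $\mathcal B$.**

Let $X=(0,1)\setminus\mathbb Q$. A word $u$ acts by the Möbius map of $M_u$, which prefixes the digits $u$ to $x$. Let $I_u=u([0,1])$ be its cylinder and $u^\infty\in I_u$ its fixed point. Write $x|k$ for the first $k$ digits of $x$. On $[0,1]$ we have the standard estimates
$$|u'|\asymp|I_u|\le2^{-|u|},\qquad|u''|\le2|u'|,\qquad\sum_{|u|=k}|I_u|^{1-\varepsilon}\ll e^{C\varepsilon k}\quad(0\le\varepsilon\le\tfrac14).\tag{4.1}$$

On $X\times\mathcal X$ define $\Phi(x,\Lambda)=(M_a^{-1}x,M_a^{-1}\Lambda)$, where $a=x|1$. We write $(\Phi^k)'$ for the derivative of the first coordinate of $\Phi^k$. Put $\mu_n=\mathrm{Leb}\times P_n$, allowing $n=\infty$. Since $P_n$ is $\mathrm{GL}_2(\mathbb Z)$-invariant, $\Phi^i_*\mu_n\le C\mu_n$ for all $i$.

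The *slope* of a vector $(v_1,v_2)$ is $v_1/v_2$. A *pattern* of a lattice $\Lambda$ consists of an ordered basis $(e,f)$ and a label $b\ge1$. It determines two closed arcs $K\subset J$ in $\mathbb P^1(\mathbb R)$:

* $J$ is the set of slopes in the cone spanned by $e$ and $f$;
* $K$ is the set of slopes in the cone spanned by $be+(b+1)f$ and $(b+1)e+(b+2)f$.

For $e=(-1,1)$ and $f=(1,0)$ we get $J=[-1,\infty]$ and $K=I_b$. The *height* of the pattern is the absolute value of the second coordinate of $(b+1)e+(b+2)f$. The pattern is *bad* if $b\notin\mathcal B$.

Put $\chi(x,\Lambda)=0$ if $x|1\notin\mathcal A$, or if $\Lambda$ has a bad pattern with
$$x\in K,\qquad J\subset[0,1],\qquad J\not\subset I_{x|1}.$$
Put $\chi(x,\Lambda)=1$ otherwise. Define $\chi^R$ in the same way, using only patterns of height at most $R$.

Let $\chi_k=\prod_{i<k}\chi\circ\Phi^i$. The $i$th factor tests the patterns with $J\subset I_{x|i}$ and $J\not\subset I_{x|(i+1)}$. Hence $\chi_k(x,\Lambda)=1$ exactly when
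$$x|k\in\mathcal A^k,\ \text{ and }\Lambda\text{ has no bad pattern with }x\in K,\ J\subset[0,1],\ J\not\subset I_{x|k}.\tag{4.2}$$

**Lemma 4.1.** Let $u$ have even length $k$, let $\gamma=M_u$, and let $\sigma\in\mathcal S_n$ satisfy $\gamma\sigma=\sigma$. Then $\chi_k(u^\infty,\sigma)=w_{\mathcal A}(\gamma)\,w_{\mathcal B}(\gamma_\sigma)$.

*Proof.* Let $x=u^\infty$ and $x'<-1$ be the attracting and repelling fixed points of $\gamma$. By Galois's theorem, a quadratic irrational in $(0,1)$ is purely periodic exactly when its conjugate is less than $-1$. Apply this in every basis of $\sigma$. It shows that $b$ occurs in the word of $\gamma_\sigma$ exactly when $\sigma$ has a pattern with label $b$, $x\in K$ and $x'\notin J$.

A high power of $\gamma$ carries such a pattern to one with $x\in K$ and $J\subset[0,1]$. Conversely, $J\subset[0,1]$ implies $x'\notin J$. By periodicity, $\chi_k(x,\sigma)=\chi_{k'}(x,\sigma)$ for all $k'\ge k$. Now let $k'\to\infty$ in (4.2). ∎

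Write $\operatorname{osc}_jf(x,\Lambda)$ for the oscillation of $f(\cdot,\Lambda)$ on $X\cap I_{x|j}$.

**Lemma 4.2.** Let $0<\eta\le1$ and $R\ge1$. The lattices with a nonzero vector shorter than $\eta$ have $P_n$-measure $O(\eta^2)$, including for $n=\infty$. Every other lattice $\Lambda$ satisfies
$$\mathrm{Leb}\{x:\chi\ne\chi^R\}\ll\eta^{-3/2}R^{-1/4},\qquad\mathrm{Leb}\{x:\operatorname{osc}_j\chi\ne0\}\ll\eta^{-3/2}\theta^j.$$

*Proof.* For $n=\infty$ the first claim is (F4). For finite $n$, a vector $v\in\mathbb Z^2$ with $\gcd(v_1,v_2,n)=d$ lies in at most $2d$ members of $\mathcal S_n$. There are $O(\eta^2n/d^2)$ such nonzero vectors shorter than $\eta\sqrt n$. Summing over $d\mid n$ proves the first claim.

Consider a pattern with $J\subset[0,1]$. After a common change of sign, $e$ and $f$ have second coordinates $y_1,y_2\ge\eta/\sqrt2$. Put $y=y_1+y_2$. Since $|J|=1/(y_1y_2)\le1$, we have $y\ge2$ and $|J|\ll1/(\eta y)$. The height is at least $by$, and $|K|\le2(\text{height})^{-2}$. So for fixed $(e,f)$, the arcs $K$ of height greater than $R$ fill one interval, of length
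$$\ll R^{-1/2}\sum_b(by)^{-3/2}\ll R^{-1/2}y^{-3/2}.$$

Discard the interval of those $x$ whose first digit exceeds $R^{1/4}$. For the remaining $x$, each pattern tested by $\chi$ has a point $z=1/a$, with $a\le R^{1/4}+1$, in the interior of $J$.

Fix such a $z$. Farey edges do not cross, so the arcs $J\subset[0,1]$ with $z$ in their interior form a nested chain. Along this chain $y$ increases by at least $\eta/\sqrt2$ at each step. So $\sum y^{-3/2}\ll\eta^{-3/2}$. Only $O(R/\eta)$ members of the chain have $y\le R$, and the others lie within $O(1/(\eta R))$ of $z$.

Now sum over $z$. We find that $\chi=\chi^R$ outside $O(R^2/\eta)$ intervals of total length $O(\eta^{-3/2}R^{-1/4})$. Outside these intervals $\chi^R$ has $O(R^3/\eta)$ jumps. Hence the set where $\operatorname{osc}_j\chi\neq0$ has measure $O\bigl(\eta^{-3/2}(R^{-1/4}+2^{-j}R^3)\bigr)$. Take $R=2^{j/4}$. ∎

Bad patterns with $J\subset[0,1]$ have height greater than $A$, so $\chi^A$ tests only the first digit. Optimizing $\eta$ in Lemma 4.2 therefore gives
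$$\mu_n\{\chi\ne\chi^R\}\ll R^{-c},\qquad\int\operatorname{osc}_j\chi\,d\mu_n\ll\theta^j,\qquad\mu_n\{\chi=0\}\ll A^{-c}.\tag{4.3}$$

## 5. A spectral gap that is uniform in $n$

Let $n$ be finite and $\mu=\mu_n$. For functions on $X\times\mathcal S_n$ put
$$\mathcal L_sf(x,\sigma)=\sum_{a\ge1}(a+x)^{-2s}f\Bigl(\frac1{a+x},M_a\sigma\Bigr),\qquad\mathcal K_sf=\mathcal L_s(\chi f).$$
Then $\mathcal K_s^kf=\mathcal L_s^k(\chi_kf)$. The operator $\mathcal L=\mathcal L_1$ preserves $\mu$-integrals. Put $\Pi f=h\int f\,d\mu$, where $h(x)=1/((1+x)\log2)$ is the Gauss density. We treat $\{\chi=0\}$ as a small hole, in the spirit of Keller and Liverani [KL].

Let $\|\cdot\|_2$ be the norm of $L^2(\mu)$, and define
$$\|f\|_w^2=\int\sup_x|f(x,\sigma)|^2\,dP_n(\sigma).$$
By (4.1), the powers $\mathcal L^k$ are uniformly bounded in both norms. For $F\ge0$ and $0\le\varepsilon\le1/4$, Hölder's inequality gives
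$$\|\mathcal L_{1-\varepsilon}^kF\|_w\ll e^{C\varepsilon k}\,\|\mathcal L^kF\|_w^{1-4\varepsilon}\,\|F\|_w^{4\varepsilon}.\tag{5.1}$$

**Lemma 5.1.** For $f\in C^1([0,1];L^2(P_n))$ we have $\|\mathcal L^kf-\Pi f\|_w\ll\theta^k\|f\|_{C^1}$.

*Proof.* For $f$ independent of $\sigma$ this is the Gauss–Kuzmin–Lévy theorem. So suppose that $f(x,\cdot)$ has mean zero for every $x$. Write $\|f\|_\infty=\sup_x\|f(x,\cdot)\|_{L^2(P_n)}$. The normalized operator $\mathcal Nf=h^{-1}\mathcal L(hf)$ satisfies
$$\mathcal N^kf(x,\sigma)=\sum_{|u|=k}p_u(x)f(ux,M_u\sigma),\qquad\sum_u p_u=1,\quad p_u\asymp|I_u|,\quad|p_u'|\ll p_u.$$
Hence $\|(\mathcal N^kf)'\|_\infty\le C2^{-k}\|f'\|_\infty+C\|f\|_\infty$.

Write each word of length $k$ as $uv$ with $|v|=2$, and replace $f(uvx,\cdot)$ by $f(u(0),\cdot)$. This costs $O(2^{-k}\|f'\|_\infty)$. For fixed $u$, each $v\in\{1,2\}^2$ carries a proportion $\gg1$ of the weight. For $v,\tilde v\in\{1,2\}^2$ the elements $M_vM_{\tilde v}^{-1}$ generate $\mathrm{SL}_2(\mathbb Z)$. So (F2) and the parallelogram law give
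$$\|\mathcal N^kf\|_\infty\le(1-c)\|f\|_\infty+C2^{-k}\|f'\|_\infty.$$

Choose a small $\beta>0$ and then a large $k$. The two inequalities show that $\mathcal N^k$ strictly contracts the norm $\|f\|_\infty+\beta\|f'\|_\infty$. Finally, $\|f\|_w\ll\|f\|_{C^1}$ by the Sobolev inequality in $x$. ∎

**Lemma 5.2.** For $F\ge0$ we have $\|\mathcal L^j(F\operatorname{osc}_j\chi)\|_w\ll\theta^j\|F\|_w$.

*Proof.* We may assume that $F$ depends only on $\sigma$. By Lemmas 4.2 and 5.1, the lattices with a nonzero vector shorter than $\eta$ contribute $O((\eta+\theta^j)\|F\|_w)$.

Now suppose $F$ vanishes on those lattices. The function $\operatorname{osc}_j\chi$ is constant on cylinders of depth $j$. So Cauchy–Schwarz and Lemma 4.2 give
$$\|\mathcal L^j(F\operatorname{osc}_j\chi)\|_w^2\ll\int F^2\operatorname{osc}_j\chi\,d\mu\ll\eta^{-3/2}\theta^j\|F\|_w^2.$$
Take $\eta=\theta^{j/3}$. ∎

By Lemma 5.2 and (5.1), we can fix absolute constants $\alpha\in[7/8,1)$ and $\varrho>1$ such that, for all $F\ge0$ and $j\ge0$,
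$$\varrho^j\|\mathcal L_\alpha^j(F\operatorname{osc}_j\chi)\|_w+\varrho^j2^{-j}\|\mathcal L_\alpha^jF\|_w\ll\|F\|_w.\tag{5.2}$$
We work in the Banach space of bounded Borel functions with finite norm
$$\|f\|=\|f\|_w+\sup_{j\ge0}\varrho^j\|\mathcal L_\alpha^j\operatorname{osc}_jf\|_w.$$
By (5.2), $\|h\|\ll1$ and $\|\chi f\|\ll\|f\|$. From now on $|s-1|\le1-\alpha$, and $\xi$ denotes a quantity of the form $e^{C|s-1|}$.

**Lemma 5.3.** We have
$$\|\mathcal K_s^kf\|\ll\xi^k\bigl(\theta^k\|f\|+\|f\|_2\bigr),\tag{5.3}$$
and the same holds for $\mathcal L_s$. Also
$$\|\mathcal L^kf-\Pi f\|_w\ll\theta^k\|f\|.\tag{5.4}$$

*Proof.* We have the pointwise inequalities
$$\operatorname{osc}_j(\mathcal L_s^mF)\ll\mathcal L_\alpha^m\operatorname{osc}_{j+m}F+2^{-j}\sup_x\mathcal L_\alpha^m|F|,$$
$$\operatorname{osc}_{j+m}(\chi_mf)\le2\operatorname{osc}_{j+m}f+|f|\sum_{i<m}(\operatorname{osc}_{j+m-i}\chi)\circ\Phi^i.$$
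Also $\mathcal L_\alpha^{j+m}(|f|\cdot g\circ\Phi^i)=\mathcal L_\alpha^{j+m-i}(g\,\mathcal L_\alpha^i|f|)$. So (5.2) gives
$$\|\mathcal K_s^mf\|\le C\varrho^{-m}\|f\|+C_m\|f\|_w.$$
Fix $m$ with $C\varrho^{-m}\le1/2$ and iterate, using $\|\mathcal K_s^kf\|_w\ll\xi^k\|f\|_w$. This gives
$$\|\mathcal K_s^kf\|\ll\theta^k\|f\|+\xi^k\|f\|_w.$$

On each cylinder of depth $k$, bound $|f|$ by its average plus its oscillation. Cauchy–Schwarz and (4.1) then give
$$\|\mathcal K_s^kf\|_w\ll\xi^k\|f\|_2+\varrho^{-k}\|f\|.$$
Splitting $k$ into two halves and composing the last two estimates proves (5.3). The operator $\mathcal L_s$ is the case $\mathcal A=\mathcal B=\mathbb N$.

For (5.4), put $j=\lfloor k/2\rfloor$. Let $f_j$ be obtained by freezing $f$ at one point of each cylinder of depth $j$. Then $\|\mathcal L^j|f-f_j|\|_w\le\varrho^{-j}\|f\|$ and $\|\mathcal L^jf_j\|_{C^1}\ll\|f\|_w$. Apply Lemma 5.1 to $\mathcal L^jf_j$. ∎

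The family $\mathcal K_s$ is uniformly bounded and pointwise holomorphic in $s$. It is therefore holomorphic in operator norm, and $\|\mathcal K_s-\mathcal K_1\|\ll|s-1|$.

**Proposition 5.4.** There is an absolute $r_0>0$ such that, for $A$ larger than an absolute constant and $|s-1|\le r_0$,
$$\mathcal K_s^k=\lambda(s)^kQ_s+O(\theta^k).\tag{5.5}$$
Here $Q_s$ is a rank-one spectral projection of $\mathcal K_s$, with $\|Q_s\|\ll1$ and $|\int Q_s1\,d\mu-1|\le\frac12$. The eigenvalue $\lambda(s)$ is holomorphic, satisfies $|\lambda(s)|\asymp1$, and is positive for real $s$.

*Proof.* We have
$$|\mathcal L^mf-\mathcal K_1^mf|\le\sum_{i<m}\mathcal L^{m-i}\bigl((1-\chi)\mathcal L^i|f|\bigr).$$
The function $(1-\chi)\mathcal L^i|f|$ has norm $O(\|f\|)$. By (4.3) its integral is $O(A^{-c}\|f\|)$. For $i\le m/2$, apply (5.4) to $\mathcal L^{m-i}$. For $i>m/2$, apply (5.4) to $\mathcal L^i$ and use $\|(1-\chi)h\|_2\ll A^{-c}$. We obtain
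$$\|(\mathcal K_1^m-\Pi)f\|_2\ll m(\theta^m+A^{-c})\|f\|.$$
By (5.3), it follows that $\|\mathcal K_1^{2m}-\mathcal K_1^m\Pi\|\ll m(\theta^m+A^{-c})$.

The function $g=\mathcal K_1^mh$ satisfies $\|g\|\ll1$ and $\int g\,d\mu=1+O(mA^{-c})$. So $Qf=g\int f\,d\mu\big/\!\int g\,d\mu$ is a rank-one projection of bounded norm, with $\int Q1\,d\mu=1$. Choose $m$ large, and then $A$ large and $r_0$ small. This makes $\|\mathcal K_s^{2m}-Q\|$ smaller than any prescribed absolute constant.

The resolvent of $Q$ is uniformly bounded outside the discs $|z|<1/2$ and $|z-1|<1/4$. Hence so is the resolvent of $\mathcal K_s^{2m}$. Its spectral projection $Q_s$ for the second disc is close to $Q$, has rank one, and commutes with $\mathcal K_s$. Also $\|\mathcal K_s^{2mk}(1-Q_s)\|\ll2^{-k}$. This proves (5.5).

For real $s$ we have $\int\mathcal K_s^k1\,d\mu\ge0$ for every $k$, which forces $\lambda(s)>0$. ∎

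We may later decrease $r_0$ and increase $A$ without changing the constants in (5.5). For real $s$ put
$$G_n(k,s)=\int\chi_k\,|(\Phi^k)'|^{1-s}\,d\mu_n.\tag{5.6}$$
For finite $n$ this equals $\int\mathcal K_s^k1\,d\mu$.

Since $1-CkA^{-c}\le G_n(k,1)\le1$, we have $\lambda(1)\to1$ uniformly as $A\to\infty$. So we may assume that $\lambda$ is as close to $1$ as we wish on the disc $|s-1|\le r_0$.

Since $|(\Phi^k)'|\gg2^k$, we have $(\log\lambda)'\le-\log2$ on the real axis. By Cauchy's estimates we may assume $\operatorname{Re}(\log\lambda)'\le-1/2$ on the whole disc. So for large $A$ there is a unique real $\delta_n=\delta_n(\mathcal A,\mathcal B)$ in the disc with $\lambda(\delta_n)=1$. It satisfies
$$|\log\lambda(s)|\asymp|s-\delta_n|,\qquad\delta_n\to1\ \text{ uniformly as }A\to\infty.\tag{5.7}$$

## 6. Periodic orbits

**Proposition 6.1.** There is an absolute $r\in(0,1/32]$ such that the following holds for $A$ larger than an absolute constant. The series
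$$D_n(s)=\sum_{t\ge3}\langle w_{\mathcal A},T_nw_{\mathcal B}\rangle_t\,e^{-s\ell_t}\qquad(\operatorname{Re}s>1)$$
continues meromorphically to $|s-1|\le4r$. On that disc, $D_n(s)-\dfrac1{s-\delta_n}$ is holomorphic and $O(n^2)$.

*Proof.* Put
$$Z_k(s)=\sum_{\sigma\in\mathcal S_n}\ \sum_{|v|=k,\ M_v\sigma=\sigma}\chi_k(v^\infty,\sigma)\,|v'(v^\infty)|^s.$$
By a variant of Ruelle's comparison of periodic orbits with transfer operators, we first show that on an absolute disc about $1$,
$$Z_k(s)=\lambda(s)^k+O(n^2\theta^k).\tag{6.1}$$

Let $j=\lfloor\varepsilon k\rfloor$, where $\varepsilon$ is a small absolute constant. By (4.1) there is a set $\mathcal U$ of at most $C^j$ words of length $j$ whose cylinders cover all of $[0,1]$ except measure $O(2^{-j})$. Choose $x_u\in X\cap I_u$, and let $1_{u,\sigma}$ be the indicator of $I_u\times\{\sigma\}$. Put
$$Z_k^*=\sum_\sigma\sum_{u\in\mathcal U}(\mathcal K_s^k1_{u,\sigma})(x_u,\sigma).$$
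This is the sum of $\chi_k(vx_u,\sigma)|v'(x_u)|^s$ over those pairs $(v,\sigma)$ in $Z_k$ for which $v$ begins with some $u\in\mathcal U$.

For any set $\mathcal V$ of words of length $k$, Cauchy–Schwarz gives
$$\sum_{v\in\mathcal V}|I_v|^{\operatorname{Re}s}\ll\xi^k\Bigl(\sum_{v\in\mathcal V}|I_v|\Bigr)^{1/2}.$$
So the omitted words contribute $O(n\xi^k\theta^j)$. The same bound covers the replacement of $v'(v^\infty)$ by $v'(x_u)$.

The points $v^\infty$ and $vx_u$ share their first $k+j$ digits. So the two values of $\chi_k$ agree unless $\operatorname{osc}_j\chi=1$ at $\Phi^i(v^\infty,\sigma)$ for some $i<k$. The map $\Phi$ permutes the fixed points of $\Phi^k$ and preserves their weights $|v'(v^\infty)|$. By (4.3), these terms therefore contribute $O(kn\xi^k\theta^j)$. Altogether,
$$Z_k-Z_k^*\ll kn\xi^k\theta^j.$$

Write $Q_sf=\nu(f)\varphi$ with $\|\varphi\|=1$, $\|\nu\|\ll1$ and $\nu(\varphi)=1$. Put $\tilde\varphi=\sum_{\sigma}\sum_{u\in\mathcal U}\varphi(x_u,\sigma)1_{u,\sigma}$. We have $\|1_{u,\sigma}\|\ll C^j$, and point evaluations have norm $O(n^{1/2})$. So (5.5) gives
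$$Z_k^*=\lambda^k\nu(\tilde\varphi)+O(n^2C^j\theta^k).$$

Also $\|\tilde\varphi\|\ll n^2C^j$. Since $\int\operatorname{osc}_j\varphi\,d\mu\le\varrho^{-j}$ and $\sup|\varphi|\ll n^{1/2}$, we have $\|\varphi-\tilde\varphi\|_2\ll n\theta^j$. By (5.3),
$$\lambda^k\bigl(1-\nu(\tilde\varphi)\bigr)=\nu\bigl(\mathcal K_s^k(\varphi-\tilde\varphi)\bigr)\ll n^2\xi^k(C^j\theta^k+\theta^j).$$
Choosing first $\varepsilon$ and then $r_0$ small proves (6.1).

A class $\gamma\in\mathcal C_t$ of word length $k$ is represented by exactly $k\,m(\gamma)/(2\ell_t)$ words $v$. Each of them has $|v'(v^\infty)|=e^{-\ell_t}$. By Lemma 4.1,
$$D_n(s)=-\frac d{ds}\sum_{k\ge2\text{ even}}\frac2kZ_k(s).$$
By (6.1), on a smaller disc this equals $\frac d{ds}\log(1-\lambda(s)^2)$ plus a holomorphic function that is $O(n^2)$. By (5.7), the holomorphic function $(1-\lambda(s)^2)/(s-\delta_n)$ has modulus $\asymp1$. So its logarithmic derivative is bounded on a smaller disc. ∎

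From now on $\mathcal A$ is finite and $\delta=\delta_{\mathcal A}$. Recall that $\delta$ is the abscissa of convergence of $\sum|I_u|^s$, summed over all words in $\mathcal A$ [G].

For the pair $(\mathcal A,\mathbb N)$ we have $G_n(k,s)\asymp\sum_{u\in\mathcal A^k}|I_u|^s$, which identifies $\delta_n(\mathcal A,\mathbb N)$. By self-adjointness, the pairs $(\mathcal A,\mathbb N)$ and $(\mathbb N,\mathcal A)$ have the same series $D_n$. Hence
$$\delta_n(\mathcal A,\mathbb N)=\delta_n(\mathbb N,\mathcal A)=\delta,\qquad\delta_n(\mathbb N,\mathbb N)=1.\tag{6.2}$$

## 7. Independence of the two conditions

**Proposition 7.1.** We have $\delta_n(\mathcal A,\mathcal A)\le2\delta-1+O(n^{-c})$.

*Proof.* Steps 1 and 2 apply to any pair of alphabets, and to real $s$ with $|s-1|\le r_0$.

*Step 1: comparison with Haar measure.* We claim that
$$G_n(k,s)-G_\infty(k,s)\ll C^kn^{-c}.\tag{7.1}$$
The weight $|(\Phi^k)'|^{1-s}$ has $L^2$ norm $O(C^k)$. So it suffices to bound
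$$\int_X\Bigl|\int\chi_k(x,\cdot)\,dP_n-\int\chi_k(x,\cdot)\,dP_\infty\Bigr|\,dx$$
by $O(C^kn^{-c})$.

Put $R=n^{1/100}$. By (4.3), replacing $\chi$ by $\chi^R$ in all $k$ factors costs $O(kR^{-c})$. By (4.1), discarding the $x$ with $|I_{x|k}|<1/R$ costs $O(C^kR^{-1/4})$. Fix a remaining $x$, and let $E\subset\mathcal X$ be the set on which all $k$ truncated factors equal $1$.

The value $\chi^R(y,\Lambda)$ is determined by the position of the vectors of $\Lambda$ relative to six segments of length $O(R)$. Three are the sides of the triangle $0\le v_1\le v_2\le R$. The other three are the segments in this triangle whose slopes are $y$ and the two endpoints of $I_{y|1}$. So if $\|g-I\|\le\zeta$ with $\zeta$ small, then $\chi^R(y,g\Lambda)=\chi^R(y,\Lambda)$ unless $\Lambda$ has a nonzero vector within $O(\zeta R)$ of these segments. By (F4), that event has probability $O(\zeta R^2)$.

Let $B=\{g\in\mathrm{SL}_2(\mathbb R):\|g-I\|\le R^{-4}\}$, in the Frobenius norm, so that $B=B^{-1}$. For $i\le k$ we have $\|M_{x|i}\|^2\ll R$. So conjugating $B$ by $M_{x|i}$ gives perturbations with $\zeta\ll R^{-3}$. Hence
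$$P_\infty(BE)\le P_\infty(E)+O(k/R).$$

On the set $B\mathbb Z^2$, which has measure $\gg R^{-12}$, we have $\mathbf T_n1_{BE}\ge P_n(E)$. By (F3),
$$P_n(E)\le P_\infty(E)+O(k/R+R^6n^{-1/5}).$$
The same argument applies to the complement of $E$. This proves (7.1).

*Step 2: the limiting exponent.* Write $\lambda_n$ for the eigenvalue in (5.5). Since $\lambda_n$ is close to $1$,
$$G_n(k,s)=c_n(s)\lambda_n(s)^k\bigl(1+O(\theta^k)\bigr),\qquad\tfrac12\le c_n(s)\le\tfrac32.$$
Let $n'\ge n$, and take $k=\lfloor c'\log n\rfloor$ with $c'$ small. Use (7.1) to compare the ratios $G(k+1,s)/G(k,s)$ for $n$ and $n'$. This gives $\lambda_n(s)-\lambda_{n'}(s)\ll n^{-c}$.

So $\lambda_n$ has a limit $\lambda_\infty$. By (5.7), $\delta_n=\delta_\infty+O(n^{-c})$ for some $\delta_\infty$. Letting $n\to\infty$ with $k$ fixed shows that $G_\infty(k,s)\asymp\lambda_\infty(s)^k$ for large $k$. Thus
$$\sum_kG_\infty(k,s)<\infty\iff s>\delta_\infty.\tag{7.2}$$

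*Step 3: the bound $\delta_\infty(\mathcal A,\mathcal A)\le2\delta-1$.* In this step constants may depend on $\mathcal A$ and $s$.

Let $\beta(\rho)$ be the Haar probability that a lattice has no pattern with label outside $\mathcal A$ such that $0\in K$, $J\subset[-1,1]$ and $|J|>\rho$. The function $\beta$ is nondecreasing. Haar measure is invariant under translations and dilations of slopes. So if the first two conditions are replaced by $x\in K$ and $J\subset[x-d,x+d]$, the probability becomes $\beta(\rho/d)$.

First take the pair $(\mathbb N,\mathcal A)$. Let $|u|=k$ and let $x$ lie in the middle third of $I_u$. An arc $J\ni x$ with $J\not\subset I_u$ has $|J|>|I_u|/3$. So (4.2) gives $\int\chi_k(x,\cdot)\,dP_\infty\ge\beta(|I_u|/3)$. By (6.2) and (7.2),
$$\sum_u|I_u|^s\,\beta(|I_u|/3)<\infty\qquad(s>\delta),$$
where the sum is over all words. For small $\rho$ there are $\gg1/\rho$ words with $|I_u|\ge3\rho$. Hence $\beta(\rho)\ll\rho^{1-s}$ for $\delta<s<1$.

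Now take the pair $(\mathcal A,\mathcal A)$. If $u=x|k\in\mathcal A^k$ with $k\ge2$, then $x$ is at distance at least $d=d(\mathcal A)>0$ from $0$ and $1$. So (4.2) gives $\int\chi_k(x,\cdot)\,dP_\infty\le\beta(|I_u|/d)$. Therefore
$$\sum_{k\ge2}G_\infty(k,s')\ll\sum_{k\ge2}\ \sum_{u\in\mathcal A^k}|I_u|^{s'+1-s}.$$
This is finite when $s'+1-s>\delta$. Let $s\downarrow\delta$ and apply (7.2). Together with Step 2, this proves the proposition. ∎

## 8. Proof of Theorem 1

Put $\kappa=1-\delta$. Fix an absolute $A$ so large that all the preceding results hold and $|\delta_n-1|\le r/100$ for all $n$ and all pairs of alphabets. By (6.2), $\kappa\le r/100$.

The continued fractions that omit any one given digit form a set of dimension less than $1$. So there is an absolute $\delta_0<1$ such that $\delta_{\mathcal A}>\delta_0$ implies $\{1,\dots,A\}\subset\mathcal A$.

Put $\phi_j(\ell)=r^{j+1}\ell^je^{-r\ell}/j!$. For $1-r<a\le1$, differentiate $D_n$ $j$ times at $s=a+r$. Proposition 6.1 and Cauchy's estimate on a circle of radius $3r$ give
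$$\sum_t\langle w_{\mathcal A},T_nw_{\mathcal B}\rangle_t\,e^{-a\ell_t}\phi_j(\ell_t)=\Bigl(\frac r{r+a-\delta_n}\Bigr)^{j+1}+O(n^23^{-j}).\tag{8.1}$$
This holds for every pair of alphabets considered above.

Take $j=\lceil2r\log N\rceil$ and $P=2^{j/5}$. Form $S$ as in Section 2, with $w=w_{\mathcal A}$. Consider the variance
$$W=\sum_te^{-\ell_t}\phi_j(\ell_t)\,\bigl\langle e^{\kappa\ell_t}S-1,\ e^{\kappa\ell_t}S-1\bigr\rangle_t.$$
Expanding it gives four kinds of terms.

* **The constant term.** By (8.1) with $n=1$ and $a=1$, it is $1+O(3^{-j})$.

* **The cross terms.** By (8.1) with $a=\delta$, and (6.2), they total $-2+O(P^23^{-j})$.

* **The terms with $p\ne q$.** Here $\langle T_pw,T_qw\rangle_t=\langle w,T_{pq}w\rangle_t$. By (8.1) with $a=2\delta-1$, and Proposition 7.1, they total at most $1+O(jP^{-c}+P^43^{-j})$.

* **The terms with $p=q$.** Lemma 2.1 gives
$$\langle T_pw,T_pw\rangle_t\le H(t)\bigl(4+(p+1)^2\,1_{t\equiv\pm2\ (p^2)}\bigr).$$
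Also $\phi_j(\ell)\ll0.97^{-j}e^{-0.03r\ell}$ and $2\kappa\le0.02r$. So, by (F1), these terms total $O(0.97^{-j}/|\mathcal P|)$.

The main terms cancel, so $W\ll e^{-cj}\ll N^{-c}$.

For $N/2<t\le N$ we have $r\ell_t=j+O(1)$, so $\phi_j(\ell_t)\gg j^{-1/2}$ by Stirling's formula. Cauchy–Schwarz on each $\mathcal C_t$ now gives
$$\sum_{N/2<t\le N}H(t)\,\Bigl|\frac{e^{\kappa\ell_t}\langle S,1\rangle_t}{H(t)}-1\Bigr|^2\ll N^{2-c}.$$
By (F1) and Chebyshev's inequality,
$$e^{\kappa\ell_t}\langle S,1\rangle_t=H(t)\bigl(1+O(N^{-c})\bigr)$$
for all but $O(N^{1-c})$ of these $t$. By (2.1), $\langle S,1\rangle_t=H_{\mathcal A}(t)(1+O(N^{-c}))$ outside a further set of size $O(N^{1-c})$. Finally $e^{\ell_t}=t^2+O(1)$. Summing over dyadic ranges proves the asymptotic formula.

A class of word length $k$ is represented by $k\,m(\gamma)/(2\ell_t)$ words, and $k\asymp_{\mathcal A}\ell_t$ for words over $\mathcal A$. Distinct words give distinct matrices. So $\mathcal M_{\mathcal A}(t)\asymp_{\mathcal A}H_{\mathcal A}(t)$, and the last assertion follows from (F1). ∎

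## 9. Proof of Theorem 3

We use the Jacobi symbol invariant with which Rickards and Stange [RS] found reciprocity obstructions in semigroup orbits of vectors. Put
$$\mathsf L^x=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad\mathsf U^y=\begin{pmatrix}1&y\\0&1\end{pmatrix},$$
so that $M_aM_b=\mathsf L^a\mathsf U^b$. Every letter of $\mathcal A$ is $0$ modulo $4$ and $1$ modulo $25$. Let $t=80p^2+2$.

*Dimension.* We have $|I_u|\ge\prod_i(a_i+1)^{-2}$. For large $k$ we have $\sum_{a\in\mathcal A}(a+1)^{-1}>1$. Hence $\delta_{\mathcal A}>1/2$.

*Admissibility.* The closure of $\Gamma_{\mathcal A}$ in the compact group $\mathrm{SL}_2(\widehat{\mathbb Z})$ is a group. It contains $\mathsf L^{100}$, $\mathsf U^{100}$ and $\mathsf L^{76}\mathsf U^{76}$. So it contains $\mathsf L^x\mathsf U^y\mathsf L^{x'}\mathsf U^{y'}$ for all $x,y,x',y'\in76+100\widehat{\mathbb Z}$. We choose these parameters one prime at a time.

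* At primes other than $5$, take $(x,y,x',y')=(4,20p^2,0,0)$. The trace is $t$.
* At $5$, we have $t+2\equiv9\pmod{25}$. So there is $y\in1+25\mathbb Z_5$ with $(2+y)^2=t+2$. Take $x=x'=1$ and $y'=y$. The trace is again $t$.

Hence $t$ is admissible.

*The obstruction.* Suppose that $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Gamma_{\mathcal A}$ has trace $t$. It is a product of copies of $\mathsf L^4$ and $\mathsf U^4$. So $b=4b'$, $c=4c'$ and $d\equiv1\pmod{16}$.

Right multiplication by these two generators sends $(c,d)$ to $(c+4d,d)$ or to $(c,d+4c)$. Both moves preserve the Jacobi symbol $\bigl(\frac cd\bigr)$. Starting from the identity, we get $\bigl(\frac cd\bigr)=1$.

Modulo $25$, the matrix $\gamma$ is a power of $M_1$, so $b\equiv c\equiv d-a$. Hence
$$320p^2\equiv t^2-4=(d-a)^2+4bc\equiv5c^2\pmod{25}.$$
This gives $c'\equiv\pm2p\equiv\pm2\pmod5$.

The identity $d(t-2)=(d-1)^2+bc$ becomes
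$$5p^2d=\Bigl(\frac{d-1}4\Bigr)^2+b'c'.$$
In particular $c'$ is odd. Let $q$ be a prime dividing $c'$. If $q\ne p$, then $5p^2d$ is a nonzero square modulo $q$, so $\bigl(\frac dq\bigr)=\bigl(\frac5q\bigr)$. If $q=p$, then $d\equiv1\pmod p$, so $\bigl(\frac dp\bigr)=1=\bigl(\frac5p\bigr)$.

By quadratic reciprocity,
$$1=\Bigl(\frac cd\Bigr)=\Bigl(\frac d{c'}\Bigr)=\Bigl(\frac5{c'}\Bigr)=\Bigl(\frac{c'}5\Bigr)=-1.$$
This contradiction proves Theorem 3. ∎
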